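\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Proper mappings without global regularity]{Proper holomorphic mappings without global regularity: domains with D'Angelo form exact off a porous set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^{n}$ whose D'Angelo form is approximately exact outside a set that is porous in the transversal direction. We show that every proper holomorphic mapping from $\Omega$ onto a smooth bounded domain extends smoothly to $\overline{\Omega}$. The hypothesis permits an arbitrarily small Diederich--Forn\ae ss index and the failure of Condition R. In particular, the conclusion holds for worm domains of any dimension and any amount of winding.
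\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A basic conjecture in several complex variables asserts that a proper holomorphic mapping $F:\Omega\to\Omega'$ between smooth ($C^{\infty}$) bounded domains in $\C^{n}$ extends smoothly to $\overline{\Omega}$; see \cite{PSS17}. Fefferman proved this for biholomorphisms of strictly pseudoconvex domains (\cite{Fefferman74}). By \cite{BellLigocka80, Bell81, BellCatlin82, DF82}, it holds whenever $\Omega$ is pseudoconvex and satisfies Condition R, that is, its Bergman projection preserves $C^{\infty}(\overline{\Omega})$. This implication is a principal reason for studying global regularity in the $\db$--Neumann problem. Global regularity is known when the boundary has Property (P), and when the D'Angelo form is approximately exact on the null space of the Levi form (\cite{BoasStraube93, Straube10}). Liu and Straube obtained it from Diederich--Forn\ae ss index one when the Levi eigenvalues are comparable, and noted the consequence for mappings (\cite{LiuStraube22}). For real analytic boundaries, the conjecture has recently been settled in \cite{Edigarian26}.

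These results say nothing when $\Omega$ is a worm domain (\cite{DF77a}). There the D'Angelo form has a nonzero period, the index is less than one, and Condition R fails (\cite{Barrett92, Christ96}). Higher dimensional worms were constructed in \cite{BarrettSahutoglu12, CalamaiDallAra24}. Chen determined the automorphisms of the original worm and found them to be smooth (\cite{Chen93}), but we know of no published result for proper mappings from a worm onto an arbitrary smooth domain.

\smallskip

In this paper, we show that for the mapping problem the D'Angelo form only has to be exact off an exceptional set. Denote by $\nu\in\C^{n}$ the inner unit normal, by $\pi$ the projection onto $b\Omega$, by $\Le$ the Levi form and by $\alpha$ the D'Angelo form, and put $v_{N}=\langle v,\nu\rangle$ (normalizations are in section \ref{pre}). We write $H_{\lambda}$ for the complex Hessian of $\lambda$, and call $\lambda$ \emph{self bounded} if $|\partial\lambda(v)|^{2}\leq H_{\lambda}(v)$ for all $v$.

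We say that $\alpha$ is \emph{approximately exact off a porous set} if there is a continuous function $R:b\Omega\to[0,1]$, smooth where it is positive, with the following two properties. First, there is $c>0$ such that
\begin{equation}\label{porous}
\max_{|t|\leq y}R\big(\pi(p+it\nu(p))\big)\geq cy\;,\qquad p\in b\Omega,\ 0<y<c\;.
\end{equation}
Second, for every $\ep>0$ there are a real $\psi_{\ep}\in C^{\infty}(b\Omega)$, a self bounded $\lambda_{\ep}\in C^{\infty}(\overline{\Omega})$, and a constant $C_{\ep}$ such that
\begin{equation}\label{exact}
|(\alpha+d\log R+d\psi_{\ep})(v)|^{2}\leq\ep\big(|v|^{2}+H_{\lambda_{\ep}}(v)\big)+C_{\ep}\Big(\frac{\Le(v)}{R}+\frac{|v_{N}|^{2}}{R^{2}}\Big)
\end{equation}
for all $v$ tangent to $b\Omega$ at points where $R>0$. The porous set is $\{R=0\}$, and the periods of $\alpha$ on it are unrestricted. Both Property (P) and approximate exactness on the null space give \eqref{exact} with $R\equiv1$.

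\begin{theorem}\label{main}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^{n}$ whose D'Angelo form is approximately exact off a porous set. Then every proper holomorphic mapping from $\Omega$ onto a smooth bounded domain in $\C^{n}$ extends smoothly to $\overline{\Omega}$.
\end{theorem}

Nothing is assumed about the target beyond smoothness, nor about the branching or the continuity of the mapping. The hypothesis is easy to check for domains that wind around a complex hypersurface.

\begin{corollary}\label{wind}
Let $\Omega$ be a smooth bounded pseudoconvex domain. Assume that in a neighborhood $V$ of the weakly pseudoconvex boundary points it has a defining function $\sigma-2\re(\tau e^{-iu})$, where $\tau$ is holomorphic, $u$ is pluriharmonic, $\sigma\geq0$ is smooth, and $\{\tau=0\}\cap b\Omega$ is compact in $V$. Assume also that for local conjugates $\tilde u$ of $u$, the function $s=e^{\tilde u}\sigma$ is plurisubharmonic and satisfies $|\partial s|^{2}\leq CsH_{s}$. Then the conclusion of Theorem \ref{main} holds.
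\end{corollary}

The function $\sigma$ may vanish on an open set, so that Levi flat pieces with spiraling leaves are allowed. The best known examples are the worms
\begin{equation}\label{worm}
\big|z_{1}-e^{ia\log|z_{n}|^{2}}\big|^{2}+\sum_{j=2}^{n-1}|z_{j}|^{2}+\chi(|z_{n}|^{2}-b^{2})+\chi(1-|z_{n}|^{2})<1\;,
\end{equation}
where $n\geq2$, $a>0$, $b>1$, and $\chi(t)$ is zero for $t\leq0$ and a large multiple of $e^{-1/t}$ for $t>0$ (\cite{DF77a, BarrettSahutoglu12}).

\begin{corollary}\label{worms}
Let $\Omega\subset\C^{n}$ be one of the domains \eqref{worm}, or one of the smooth worms of Calamai and Dall'Ara \cite{CalamaiDallAra24}, with any D'Angelo class. Then every proper holomorphic mapping from $\Omega$ onto a smooth bounded domain in $\C^{n}$ extends smoothly to $\overline{\Omega}$.
\end{corollary}

\emph{Remark:} We do not prove the conjecture for all pseudoconvex domains. Proposition \ref{weighted} below holds on all of them, but to use it we need, at every scale, some boundary points near which $F$ is already under control. The hypothesis supplies these points.

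\smallskip

The proof has three ingredients. The first is a weighted estimate for the functions $JF^{\beta}$, where $J$ is the Jacobian determinant of $F$ (Proposition \ref{weighted}). As in Bell's method, these are Bergman projections of rapidly vanishing functions. As in the vector field method of \cite{BoasStraube93}, the weight has to compensate for $\alpha$. But because $Je^{\xi\cdot F}$ is available for every $\xi\in\C^{n}$, the estimate can be concentrated where $F$ is nearly constant, and $\alpha$ then matters only modulo forms pulled back by $F$. The second ingredient is a quantitative version of the division theorem of \cite{BellCatlin82, DF82}. Together with a first application of the estimate, it shows that $F$ is smooth where $R>0$, with almost scale invariant bounds. Third, on that set the D'Angelo forms of the two domains can be compared, and the comparison can be carried across $\{R=0\}$ by Stokes' theorem. This yields a new weight, built from $F$ itself, and a second application of the estimate finishes the proof.

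\smallskip

Section \ref{pre} fixes notation and collects some lemmas. The weighted estimate is proved in section \ref{estimate}, and the behavior of $F$ off the porous set is studied in section \ref{off}. Theorem \ref{main} and its corollaries are proved in section \ref{proof}.

\section{Notation and Preliminaries}\label{pre}

Throughout, $F:\Omega\to\Omega'$ is a proper holomorphic mapping of smooth bounded domains and $\Omega$ is pseudoconvex. Then so is $\Omega'$. Objects attached to $\Omega'$ carry a prime. We regard $v\in\C^{n}$ as a real tangent vector, and write $F_{*}v$ for its image. The $L^{2}(\Omega)$ norm and inner product are $\|\cdot\|$ and $(\cdot,\cdot)$.

Let $\delta\in C^{\infty}(\C^{n})$ be positive exactly on $\Omega$ and equal to the signed distance to $b\Omega$ where $|\delta|<4\delta_{0}$, with $\delta_{0}$ small. Put $\nu=\nabla\delta$ and $S_{y}z=z+y\nu(z)$, $0\leq y\leq\delta_{0}$. A \emph{collar} is a set $\{0<\delta\leq\delta_{1}\}$ with $\delta_{1}<\delta_{0}$. Near $b\Omega$, let $\Le_{z}(v)$ be the value of $-H_{\delta}$ at $\pi(z)$ on $v-v_{N}\nu$, and put $Q(v)=\Le(v)+|v_{N}|^{2}$. Then
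\begin{equation}\label{levi}
-H_{\delta}(v)=\Le(v)+O(|v_{N}||v|+\delta|v|^{2})\;,\qquad Q_{x}(v)\lesssim Q_{z}(v)+|x-z|^{2}|v|^{2}\;.
\end{equation}
The second inequality holds because a nonnegative smooth function satisfies $|\nabla f|\lesssim\sqrt{f}$.

Let $\theta(v)=\im v_{N}$ and $T=i\nu$. We take for $\alpha$ the Lie derivative of $\theta$ along $T$; up to sign, this is the usual D'Angelo form of $-\delta$ (\cite{Straube10}, section 5.9). Since $d\nu$ is symmetric, near $b\Omega$ we have
\begin{equation}\label{alpha}
\alpha(v)=\im\langle v,d\nu(T)\rangle=-\im\langle d\nu(iv),\nu\rangle\;,\qquad \alpha^{0,1}=\langle\db\nu,\nu\rangle\;.
\end{equation}
We set
\[
\omega=\frac{d\delta}{\delta}+\alpha\;.
\]
The following is a quantitative form of the fact that $\alpha$ is closed on the null space of the Levi form (\cite{BoasStraube93}).

\begin{lemma}\label{closed}
Near $b\Omega$, $|d\alpha(v,w)|\lesssim Q(v)^{1/2}|w|+Q(w)^{1/2}|v|+\delta|v||w|$.
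\end{lemma}
\begin{proof}
It suffices to consider complex tangential unit vectors at the boundary. Extend them with constant coefficients in a complex tangential frame. Then
\[
d\alpha(v,w)=T(d\theta(v,w))-d\theta([T,v],w)-d\theta(v,[T,w])\;.
\]
On complex tangential vectors, $d\theta$ is a multiple of the imaginary part of the Levi form. So the first term is estimated by polarizing $|T\Le(v)|\lesssim\Le(v)^{1/2}|v|$. Next, $[T,v]$ equals $-\alpha(v)T$ plus a complex tangential vector, and $d\theta(T,w)=\alpha(w)$. The products $\alpha(v)\alpha(w)$ cancel, and the Cauchy--Schwarz inequality for $\Le$ handles what is left.
\end{proof}

By \cite{DF77b, Range78}, there is $\eta>0$, fixed from now on, such that
\begin{equation}\label{dist}
\delta^{1/\eta}\lesssim\delta'\circ F\lesssim\delta^{\eta}\;.
\end{equation}

We will use the following \emph{Taylor argument} several times. Suppose that $|\nabla^{j}G|\leq C_{j}y^{-j-C}$ on $\Omega\cap B(x,y)$ for all $j$. Given $\ep$ and $A$, on $\Omega\cap B(x,\varrho)$ with $\varrho\leq y^{1+\ep}$ the function $G$ differs by $O(y^{A})$ from a polynomial of bounded degree. Up to $O(y^{A})$, its supremum there is therefore dominated by its $L^{p}$ mean ($p>0$) over any ball in that set with radius comparable to $\varrho$.

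\begin{lemma}\label{harnack}
There is $C$ such that for every $\ep>0$ and all $x,z\in\Omega$, with $y=\min(\delta(x),\delta(z))$,
\[
\Big|\log\frac{\delta'(F(x))}{\delta'(F(z))}\Big|\leq C\log\Big(1+\frac{|x-z|}{y}\Big)+\ep|\log y|+C_{\ep}\;.
\]
\end{lemma}
\begin{proof}
By \cite{DF77b}, some power $(\delta'\circ F)^{p}$ is comparable to a positive superharmonic function $G$. The mean of $G$ over $B(x,\delta(x)/8)$ is dominated by its infimum over this ball. A chain of $O(1+\log(1+|x-z|/y))$ such balls bounds this mean in terms of $G(z)$. By \eqref{dist} and the Taylor argument for $\delta'\circ F$, the value $G(x)$ is at most $C_{\ep}\delta(x)^{-2n\ep}$ times this mean. Now exchange $x$ and $z$.
\end{proof}

The next lemma is the variant of H\"ormander's estimate due to Berndtsson and Charpentier (\cite{BernChar00}). Norms of forms with respect to a Hermitian form are the dual norms.

\begin{lemma}\label{dbar}
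Let $\varphi,\lambda\in C^{2}(\Omega)$, with $\varphi$ strictly plurisubharmonic and $\lambda$ self bounded, and put $H=H_{\varphi}+H_{\lambda}$. Let $\Phi$ be real and locally Lipschitz, with $|\partial\Phi(v)|^{2}\leq H(v)/64$. If $\db f=0$, then $\db Y=f$ has a solution with
\[
\int_{\Omega}|Y|^{2}e^{-\varphi-2\Phi}\leq16\int_{\Omega}|f|_{H}^{2}\,e^{-\varphi-2\Phi}\;.
\]
\end{lemma}
\begin{proof}
Put $\varphi_{1}=\varphi+\lambda/4$ and $\psi=\lambda/8-\Phi$, so that $|\db\psi|_{H_{\varphi_{1}}}\leq1/2$. On a relatively compact pseudoconvex subdomain, take $Y$ minimal in $L^{2}(e^{\psi-\varphi_{1}})$. Then $Ye^{\psi}$ is orthogonal to the holomorphic functions in $L^{2}(e^{-\varphi_{1}})$. Apply H\"ormander's estimate to it, absorb the term containing $\db\psi$, and exhaust $\Omega$.
\end{proof}

Averages of self bounded functions are self bounded. If $\lambda$ is plurisubharmonic and $0\leq\lambda\leq1$, then $e^{\lambda-1}$ is self bounded, with Hessian at least $H_{\lambda}/e$. By \eqref{levi}, a small multiple $\lambda_{0}$ of $C|z|^{2}-\log\delta$ is self bounded, and near $b\Omega$ its Hessian dominates
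\[
h^{0}(v)=|v|^{2}+\frac{|v_{N}|^{2}}{\delta^{2}}+\frac{\Le(v)}{\delta}\;.
\]

Say that $x$ lies \emph{at height $y$ above} $z$ if $|x-S_{y}z|\leq y/2$. A continuous field $h$ of Hermitian forms on a collar is \emph{admissible} if
\begin{itemize}
\item[(i)] $h(v)\leq C_{1}(\delta^{-2}|v_{N}|^{2}+\delta^{2c-2}|v|^{2})$ for some $c\in(0,1/2]$, and
\item[(ii)] there is a self bounded $\lambda\in C^{2}(\Omega)$ such that $h_{x}\leq C_{1}H_{\lambda}(z)$ whenever $x$ and $z$ are in the collar and $x$ lies at some height $y\in[0,\delta_{0}]$ above $z$.
\end{itemize}
Here $C_{1}$ is a large constant that depends only on $F$ and the domains. We write $|v|_{h}=h(v)^{1/2}$.

For large $C$, the function $\Psi=C|F|^{2}-(\delta'\circ F)^{1/2}$ is bounded and plurisubharmonic, and by \eqref{levi}
\begin{equation}\label{Psi}
H_{\Psi}(v)\gtrsim|F_{*}v|^{2}+(\delta'\circ F)^{-1/2}Q'(F_{*}v)
\end{equation}
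near $b\Omega$. For small $a>0$, with $\delta=\delta(z)$, put
\[
h^{a}_{z}=\delta^{(2n+7)a-2n}\int_{\Gamma(z)}H_{\Psi}\,dV,\qquad\Gamma(z)=\{x:|x-z|\leq\delta^{1-a},\ \delta(x)\geq\delta+\delta^{1+a}\}\;.
\]

\begin{lemma}\label{translate}
\emph{(a)} There are uniformly bounded, self bounded functions $\lambda^{y}$, $0<y\leq\delta_{0}$, such that $|F_{*}v|^{2}$ at $x$ is dominated by $H_{\lambda^{y}}(v)$ at $z$ whenever $\delta(z)<\delta_{0}$ and $x$ lies at height $y$ above $z$.

\emph{(b)} If $\lambda\in C^{\infty}(\overline{\Omega})$ is self bounded, then $h^{0}+H_{\lambda}+h^{a}$ is admissible on a sufficiently thin collar.
\end{lemma}
\begin{proof}
Let $0\leq\chi\leq1$ be a cutoff function, and suppose that translation by $\xi$ maps $\Omega\cap\operatorname{supp}\chi$ into $\Omega$. Completing a square shows that the Hessian of
\begin{equation}\label{patch}
\chi^{2}e^{\Psi(z+\xi)}+C\sup(|\nabla\chi|^{2}+|\nabla^{2}\chi|)\,|z|^{2}
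\end{equation}
dominates $\chi^{2}H_{\Psi}(z+\xi)$.

For (a), use finitely many $\chi$ on whose supports $\nu$ is within $1/10$ of a constant vector $\nu_{\chi}$. Average \eqref{patch} over $|\xi-y\nu_{\chi}|<3y/4$, sum over $\chi$, and exponentiate. Then apply \eqref{Psi} and the mean value inequality to $F_{*}v$.

For (b), the terms $h^{0}$ and $H_{\lambda}$ are handled by \eqref{levi} and by continuity. As $\Psi$ is bounded, $\Delta\Psi$ has mean $O(\delta(x)^{-2})$ on $B(x,\delta(x)/4)$. So $h^{a}(v)\lesssim\delta^{7a-2}|v|^{2}$, which gives (i). For (ii), let $x$ lie above $z$, with $y\leq\delta(x)<2y$ and $y$ dyadic. If $z+\xi\in\Gamma(x)$, then $|\xi|\lesssim y^{1-a}$ and $\delta(z+\xi)\geq\delta(z)+y^{1+a}$. So translation by $\xi$ increases $\delta$ on all of $B(z,y^{3a})$. Take a cover of bounded overlap by cutoffs whose supports have diameter less than $y^{3a}$. For each, integrate the first term of \eqref{patch} against $y^{-2n}dV(\xi)$ over all permitted $\xi$ with $|\xi|\lesssim y^{1-a}$. Sum, and add $Cy^{-(2n+6)a}|z|^{2}$. The result is plurisubharmonic and of size $O(y^{-(2n+6)a})$, and its Hessian at $z$ dominates $y^{-2n}\int_{\Gamma(x)}H_{\Psi}$. Multiply by $y^{(2n+7)a}$ and sum over dyadic $y\leq\delta_{1}$. For small $\delta_{1}$ the sum lies between $0$ and $1$, and (ii) follows.
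\end{proof}

\section{D'Angelo forms and weighted estimates for the Jacobian}\label{estimate}

The hypothesis of Theorem \ref{main} is not used in this section.

\begin{proposition}\label{weighted}
Let $M\geq1$, and let $\gamma$ be a smooth real one form on $\C^{n}$. For every sufficiently large even $k$ there is $\ep>0$ with the following property. Suppose that on some collar, $h$ is admissible, $\phi$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{hyp}
|d\phi(v)-\gamma(F_{*}v)|\leq M|\omega(v)|+\ep|v|_{h}\;.
\end{equation}
Then $e^{\phi}\delta^{k}\nabla^{k}(JF^{\beta})$ is square integrable on the collar for every multi--index $\beta$.
\end{proposition}

\begin{proof}
Take $\ep\leq1$. We fix integers $M_{1}\ll\kappa\ll m\ll k$, depending only on $M$, $\gamma$, $F$, and the domains. Constants implied by $\lesssim$ depend only on these data. Parameters $\vartheta,t,B,K,\ep,N,r_{0}$ will then be chosen in this order; only $r_{0}$ depends on $h$ and $\phi$. There are also two truncation parameters, $\Lambda$ and $r_{1}$. We write $C'$ for constants that may depend on anything except these two.

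\smallskip
\emph{Step 1: norms.} Let $w_{0}$ be a point in a fixed large ball in $\C^{n}$, to be selected in Step 2, and let $\ell$ be the real linear function with $d\ell=\gamma(w_{0})$. Set
\[
\Phi=\min\big(\max(\phi-\ell\circ F-C',0),\Lambda\big)\;,
\]
with $C'$ so large that $\Phi$ vanishes at the inner edge of the collar for every such $w_{0}$. Extend $\Phi$ by zero. Then
\begin{equation}\label{dPhi}
|d\Phi(v)|\lesssim|\omega(v)|+\ep|v|_{h}+|F-w_{0}||F_{*}v|\lesssim\delta^{-1}|v_{N}|+\delta^{c-1}|v|\;,
\end{equation}
by (i) and Cauchy's estimates. Put $\Phi_{r}=\Phi\circ S_{Kr}$, read as $0$ if $Kr>\delta_{0}$. For suitable $M_{1}$,
\begin{equation}\label{slope}
|\Phi_{r}-\Phi_{s}|\leq M_{1}|\log(r/s)|\;,\qquad e^{\Phi_{r}}\lesssim(\delta+r)^{-M_{1}}\;.
\end{equation}
Also, $\Phi_{r}$ varies by $O(1)$ over distances $O(r)$. The function $\Phi_{\delta}(z):=\Phi_{\delta(z)}(z)$ varies by $O(1)$ on polydiscs whose normal and tangential radii are small multiples of $\delta$ and $\delta^{1-c}$.

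For holomorphic $u\in L^{2}(\Omega)$, let
\[
\|u\|_{*}=\|u\|+\|e^{\Phi_{\delta}}\delta^{k}\nabla^{k}u\|\;.
\]
This is finite because $\Phi\leq\Lambda$. For dyadic $y$, let $n(y)$ be the sum of the $L^{2}$ norms of $e^{\Phi_{\delta}}\delta^{j}\nabla^{i}u$ over $\{y/4<\delta<4y\}$, for $i\leq j$ and $k/2\leq j\leq2k$. Put $A(r)=\sum_{y}\min(y/r,r/y)\,n(y)$. Hardy's inequality along normals and Cauchy's estimates give
\begin{equation}\label{A}
\int_{0}^{\infty}A(r)^{2}\,\frac{dr}{r}\lesssim\sum_{y}n(y)^{2}\lesssim\|u\|_{*}^{2}\;.
\end{equation}
Cauchy's estimates on the polydiscs above also show that a component of $\nabla^{j}u$ with one complex tangential argument gains a factor $y^{c}$ in these norms. For arbitrary functions $G$, we use
\[
\|G\|_{r}=\|e^{-\Phi_{r}}(\delta/r)^{\kappa}G\|\;,\qquad[G]_{r}=\sum_{i\leq m}r^{i}\|e^{-\Phi_{r}}(1+\delta/r)^{\kappa}\nabla^{i}G\|\;.
\]

We need one pairing estimate. Let $|j-k|\leq1$ and $0\leq\varrho\leq r$. Let $D$ be a differential operator with smooth coefficients, of order at most $j$ near $b\Omega$, and let $|p(\delta)|\leq(\delta+\varrho)^{j}$. Then
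\begin{equation}\label{pair}
\Big|\int_{\Omega}p(\delta)\,(Du)\circ S_{\varrho}\;\overline{G}\Big|\lesssim A(r)[G]_{r}\;.
\end{equation}
To see this, split $\Omega$ into layers $\delta+\varrho\approx y$. By \eqref{slope}, a layer with $y\geq r$ contributes $O((r/y)^{\kappa-M_{1}}n(y)[G]_{r})$. On holomorphic functions, $D$ agrees near $b\Omega$ with an operator tangential to the level sets of $\delta$, since one can subtract multiples of the $(0,1)$ normal derivative. In a layer with $y<r$, move $M_{1}+1$ tangential derivatives onto $G$. This gains $(y/r)^{M_{1}+1}$, while the weights lose $(r/y)^{M_{1}}$. Summing gives \eqref{pair}.

\smallskip
\emph{Step 2: localization.} Let $u_{\xi}=Je^{\xi\cdot F}$. Denote by $\|\cdot\|_{\circ}$ the norm $\|\cdot\|_{*}$ formed with $\ell=0$; the two are uniformly equivalent. Because $\|u_{\xi}\|_{\circ}$ grows at most exponentially in $\xi$, the function $\|u_{\xi}\|_{\circ}e^{-|\xi|^{2}/2N}$ has a maximum point $\xi_{0}$. From now on, $u=u_{\xi_{0}}$ and $w_{0}=\overline{\xi_{0}}/N$. Maximality says that
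\[
\|ue^{\xi\cdot(F-w_{0})}\|_{\circ}\leq e^{|\xi|^{2}/2N}\|u\|_{\circ}\;,\qquad\xi\in\C^{n}\;.
\]
If $G$ is a component of $F-w_{0}$, Cauchy's estimates in $\xi$ yield $\|G^{i}u\|_{\circ}\lesssim N^{-i/2}\|u\|_{\circ}$ for $i\leq k+1$. The $(k+1)$--fold commutator of $\nabla^{k}$ with $G$ vanishes, that is,
\[
\sum_{i=0}^{k+1}(-1)^{i}\binom{k+1}{i}G^{k+1-i}\nabla^{k}(G^{i}u)=0\;.
\]
So inserting the factor $|F-w_{0}|^{k+1}$ in front of $u$ and $\nabla^{k}u$ in the definition of $\|u\|_{\circ}$ gives a quantity that is $O(N^{-1/2}(1+|w_{0}|)^{k}\|u\|_{\circ})$. It follows first that $|w_{0}|\lesssim1$ (indeed, $w_{0}$ lies within distance one of $\Omega'$ when $N$ is large), as required in Step 1. It follows next that
\begin{equation}\label{loc}
\big\|\,|F-w_{0}|^{k+1}e^{\Phi_{\delta}}\delta^{k}\nabla^{k}u\big\|\lesssim N^{-1/2}\|u\|_{*}\;.
\end{equation}
In particular $|\xi_{0}|\leq C'$ and $\|u\|\leq C'$. We will prove that $\|u\|_{*}\leq C'$. This suffices: it gives $\|u_{\xi}\|_{\circ}\leq C'e^{|\xi|^{2}/2N}$ for all $\xi$, and we then differentiate in $\xi$ and let $\Lambda\to\infty$.

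\smallskip
\emph{Step 3: a test function.} Fix a smooth probability density $\rho$ supported in the unit ball, and define
\[
W_{r}(z)=\int e^{2\Phi(S_{Kr}z+r\xi)}\rho(\xi)\,dV(\xi)\;,\qquad U_{r}(z)=\Big(\frac{d}{dr}\Big)^{k}u(S_{r}z)\;,
\]
\[
b_{r}=r^{k}W_{r}U_{r}\;,\qquad b=\int_{r_{1}}^{r_{0}}b_{r}\,\frac{dr}{r}\;.
\]
Here $Kr_{0}$ is small. By \eqref{dPhi}, $W_{r}\approx e^{2\Phi_{r}}$ and $r^{i}|\nabla^{i}W_{r}|\lesssim W_{r}/K$ for $1\leq i\leq m+1$. Since $k\geq\kappa+M_{1}+2$,
\begin{equation}\label{band}
[(1+\delta/r)b_{r}]_{r}\lesssim A(r)\;.
\end{equation}

Integrate by parts $k$ times with the field $\sum\nu_{j}\partial/\partial z_{j}$, which annihilates antiholomorphic functions. This gives $(u,g)=(f,g)$ for all holomorphic $g\in L^{2}(\Omega)$, where
\[
f=\frac{2^{k}}{k!}\delta^{k}U_{0}+\delta^{k}Du
\]
and $D$ has order $k-1$ near $b\Omega$ (compare \cite{Bell81}). We claim that for $K$ large and $r_{0}$ small,
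\begin{equation}\label{positive}
\|u\|_{*}^{2}\lesssim\liminf_{r_{1}\to0}|(f,b)|+C'\;.
\end{equation}
Let $I_{r}(\varrho)=r^{k}\int\delta^{k}U_{\varrho}\overline{U_{r-\varrho}}\,W_{r}$ for $0\leq\varrho\leq r/2$. By \eqref{pair} and \eqref{band}, $(f,b_{r})=(2^{k}/k!)I_{r}(0)+O(rA(r)^{2})$. As $u$ is holomorphic,
\[
\partial_{\varrho}U_{\varrho}=-iTU_{\varrho}+(\varrho D_{k+1}u+D_{k}u)\circ S_{\varrho}\;,
\]
with $D_{j}$ of order $j$. The main terms of $dI_{r}/d\varrho$ thus combine to $-ir^{k}\int\delta^{k}T(U_{\varrho}\overline{U_{r-\varrho}})W_{r}$. Integrate by parts, using $T\delta=0$, and apply \eqref{pair} to every term. We obtain
\[
|I_{r}(0)-I_{r}(r/2)|\lesssim(K^{-1}+r)A(r)^{2}\;.
\]
The integrand of $I_{r}(r/2)$ is nonnegative, and
\[
\int_{0}^{r_{0}}I_{r}(r/2)\,\frac{dr}{r}\gtrsim\int_{\delta<r_{0}}e^{2\Phi_{\delta}}\delta^{2k}|U_{0}|^{2}\;.
\]
All other components of $\nabla^{k}u$ have a complex tangential argument, so they contribute $O(r_{0}^{c}\|u\|_{*})$ on $\{\delta<r_{0}\}$. With \eqref{A}, this proves \eqref{positive}.

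\smallskip
\emph{Step 4: $b$ is almost holomorphic.} The function $r^{k}U_{r}$ depends holomorphically on $z$ and $r\nu$. In view of \eqref{alpha},
\begin{equation}\label{dbarb}
\db b_{r}=\alpha^{0,1}\,r\partial_{r}b_{r}+e_{r}\;,\qquad e_{r}=(dW_{r}-\alpha\,r\partial_{r}W_{r})^{0,1}\,r^{k}U_{r}+\tilde e_{r}\;.
\end{equation}
Near $b\Omega$, $\tilde e_{r}$ comes from the complex tangential part of $\db\nu$. Hence $\|e^{-\Phi_{r}}(1+\delta/r)^{\kappa}\tilde e_{r}\|\lesssim r^{c}A(r)$.

The value of $dW_{r}-\alpha\,r\partial_{r}W_{r}$ at $z$ on $v$ is an average of $2e^{2\Phi}d\Phi(\tilde v)$ over the points $x=S_{Kr}z+r\xi$, where $\tilde v=v+Kr\,d\nu(v)-\alpha(v)(Kr\nu+r\xi)$. Since $\delta(x)=\delta(z)+Kr+O(r)$ and $\nu(x)=\nu(z)+O(r)$,
\[
\omega_{x}(\tilde v)=\frac{d\delta_{z}(v)+\delta(z)\alpha_{z}(v)+O(r|v|)}{\delta(x)}+O(Kr|v|)\;.
\]
The terms $Kr\alpha(v)$ have cancelled; this is the purpose of $\omega$. Also $|\tilde v-v|\lesssim\delta(x)|v|$. Let $\sigma_{r}(z)$ be the supremum of $|F(x)-w_{0}|$ over the points $x$. By \eqref{dPhi}, (ii), and Lemma \ref{translate}(a),
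\begin{multline}\label{dW}
|(dW_{r}-\alpha\,r\partial_{r}W_{r})(v)|\\
\lesssim W_{r}\big((1+\delta/r)(K^{-1}+Kr_{0}+\ep)+\sigma_{r}\big)\,H_{\lambda_{0}+\lambda+\lambda^{Kr}}(v)^{1/2}\;.
\end{multline}
If $K\gg B$, this remains true, with a constant depending on $B$, when the Hessian is evaluated at any point of $\Omega$ within $O(Br)$ of $z$, and $Kr$ in $\lambda^{Kr}$ is changed by at most ten percent.

The contribution of $\sigma_{r}$ is small. For fixed $K$ and any $\ep_{1}>0$,
\begin{equation}\label{sigma}
\int_{0}^{r_{0}}\|e^{-\Phi_{r}}(1+\delta/r)^{\kappa}\sigma_{r}b_{r}\|^{2}\,\frac{dr}{r}\leq\ep_{1}\|u\|_{*}^{2}
\end{equation}
if $N$ is large and $r_{0}$ is small. Indeed, by \eqref{band} the region $\delta>K_{1}r$ contributes $O(K_{1}^{-2}\|u\|_{*}^{2})$. For the remaining $z$, the point $S_{r}z$ and all the points $x$ lie in a box
\[
\Delta=\{\zeta:|\zeta-p|<K_{2}r,\ \re\langle\zeta-p,\nu(p)\rangle>r/2\}\;,
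\]
where $p$ is taken from an $r$--net in $b\Omega$ and $K_{2}$ depends on $K$ and $K_{1}$. Let $\Delta^{*}\subset\Omega$ be defined likewise with $2K_{2}$ and $r/4$. For a component $G$ of $F-w_{0}$ and any $\ep_{2}>0$, rescaling and normal families give
\[
\sup_{\Delta}|G|\;\|\nabla^{k}u\|_{L^{2}(\Delta)}\leq\ep_{2}\|\nabla^{k}u\|_{L^{2}(\Delta^{*})}+C(\ep_{2},K_{2})\|G^{k+1}\nabla^{k}u\|_{L^{2}(\Delta^{*})}\;,
\]
because a product of holomorphic functions vanishes only if a factor does. The overlap of the boxes and the variation of the weights on them are bounded in terms of $K_{2}$. So \eqref{sigma} follows from \eqref{loc}.

\smallskip
\emph{Step 5: correcting $b$.} Let $\ep_{3}>0$. We show that for suitable parameters there are scales $s_{j}=\vartheta^{j}s_{0}$ and functions $Z_{j}$ such that $g=b-\sum_{j}Z_{j}$ converges in $L^{2}$, is holomorphic, and
\begin{equation}\label{correct}
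\Big(\sum_{j}[Z_{j}]_{s_{j}}^{2}\Big)^{1/2}\leq\ep_{3}\|u\|_{*}+C'(1+A(r_{1}))\;.
\end{equation}
One application of Lemma \ref{dbar} would not give a smooth enough correction, so we alternate it with smoothing. As in \cite{Kohn73}, a weight $e^{-t|z|^{2}}$ makes the commutators small. In this step we insert that factor into all norms, which changes them by constants depending only on $t$. We take $s_{0}\leq1/t$ small.

Let $\{\chi_{i}\}$ be a fine partition of unity on $\overline{\Omega}$. Choose $\rho_{i}\in C_{0}^{\infty}(\C^{n})$ with integral one and vanishing moments of orders $1$ through $m$. If $\operatorname{supp}\chi_{i}$ meets $b\Omega$, we require $\re\langle\xi,\nu(z)\rangle>0$ for $\xi\in\operatorname{supp}\rho_{i}$ and $z\in\operatorname{supp}\chi_{i}$. On $\operatorname{supp}\chi_{i}$ put $E_{s}^{i}G(z)=\int G(z+s\xi)\rho_{i}(\xi)\,dV(\xi)$, and let $E_{s}=\sum\chi_{i}E_{s}^{i}$. The $E_{s}^{i}$ commute with $\db$. By \eqref{slope}, together with Taylor's formula when $s<r$,
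\begin{equation}\label{jackson}
\|(I-E_{s}^{i})G\|_{s}\lesssim\min(r/s,s/r)\,[G]_{r}\;.
\end{equation}

We construct $X_{j}$ and $Y_{j}$ so that $b-X_{j}-Y_{j}$ is holomorphic, starting from $X_{0}=0$ and $Y_{0}=b$. With $s=s_{j}$, let
\[
a_{j}=s^{m}\sum_{i\leq m}\|e^{-\Phi_{s}}(1+\delta/s)^{\kappa}\nabla^{i}X_{j}\|+\|Y_{j}\|_{s}\;.
\]
Then $a_{0}\leq C_{t}r_{0}\|u\|_{*}$. Put $X_{j+1}=E_{s}(X_{j}+Y_{j})$ and $Z_{j}=X_{j+1}-X_{j}$. Because $E_{s}$ only uses values at points where $\delta\gtrsim s$, we have $[Z_{j}]_{s}\lesssim a_{j}$. For the same reason, the first term of $a_{j+1}$ is $O(\vartheta^{m-\kappa-M_{1}}a_{j})$. Fix $\vartheta$ so that it is at most $a_{j}/4$.

Write $b=b'+b''$, where $b'$ is the part of the integral with $s/B\leq r\leq Bs$. Since $\db(X_{j}+Y_{j})=\db b$ and $\sum\db\chi_{i}=0$,
\begin{multline}\label{data}
\db\big(b-X_{j+1}-(I-E_{s})b''\big)=\sum_{i}\chi_{i}(I-E_{s}^{i})\db b'\\
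-\sum_{i}\db\chi_{i}\,(I-E_{s}^{i})b''-\sum_{i}\db\chi_{i}\,\big((E_{s}^{i}-I)X_{j}+E_{s}^{i}Y_{j}\big)\;.
\end{multline}
Solve $\db Y$ equal to this form by Lemma \ref{dbar}, and put $Y_{j+1}=Y+(I-E_{s})b''$. In the lemma we use $\Phi_{s}$ and
\[
\varphi=2t|z|^{2}-2\kappa\log(\delta/s)+C(|z|^{2}+\lambda^{Ks})\;.
\]
The self bounded function is the average of $\lambda$, of $\lambda_{0}$, and of the mean of $O(\log B)$ functions $\lambda^{Kr}$, with $r$ running through a fine geometric progression in $[s/B,Bs]$. (Functions $\lambda^{y}$ with $y>\delta_{0}$ are omitted.) By \eqref{dPhi}, $|d\Phi_{s}(v)|^{2}\lesssim h^{0}(v)+\ep^{2}H_{\lambda}(v)+H_{\lambda^{Ks}}(v)$, with a constant independent of $\kappa$. So the lemma applies when $\kappa$ and $C$ are large and $\ep$ is small. The last term of $\varphi$ is bounded independently of $t$, and $H_{\varphi}(v)\geq2t|v|^{2}$. The last sum in \eqref{data} therefore contributes at most $C_{\vartheta}t^{-1/2}a_{j}$ to $a_{j+1}$. Fix $t$ so that this is at most $a_{j}/4$. Then
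\[
a_{j+1}\leq a_{j}/2+d_{j}\;,
\]
where $d_{j}$ collects the terms containing $b'$ and $b''$.

We estimate the $\ell^{2}$ norm of $(d_{j})$. By \eqref{jackson}, \eqref{band}, and \eqref{A}, the terms with $b''$ give $C_{t}B^{-1}\|u\|_{*}$. By \eqref{dbarb}, $\db b'$ consists of $\int e_{r}\,dr/r$ and two endpoint terms $\pm\alpha^{0,1}b_{r}$. The endpoints $r=Bs$ and $r=s/B$ again give $C_{t}B^{-1}\|u\|_{*}$. The endpoints $r_{0}$ and $r_{1}$ occur for $O(\log B)$ values of $j$, and give $C'(1+A(r_{1}))$. Finally, \eqref{dW}, the sentence following it, and \eqref{sigma} show that $e_{r}$ and $E_{s}^{i}e_{r}$, measured in the metric of Lemma \ref{dbar}, give
\[
C_{t,B}\big(K^{-1}+Kr_{0}+\ep+\ep_{1}^{1/2}+r_{0}^{c}\big)\|u\|_{*}\;.
\]
Choosing $B,K,\ep,N,r_{0}$ in turn yields \eqref{correct}. Once $Bs_{j}<r_{1}$, the $d_{j}$ decay geometrically. Hence $\sum a_{j}<\infty$, the series $\sum Z_{j}$ converges in $L^{2}$, and $Y_{j}\to0$ locally. So $g$ is holomorphic.

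\smallskip
\emph{Step 6: conclusion.} By Bell's lemma (\cite{Bell81}), $e^{\xi_{0}\cdot w}$ is the Bergman projection on $\Omega'$ of a function $G$ vanishing to any prescribed order on $b\Omega'$, with bounds depending only on $|\xi_{0}|$ and that order. By the transformation formula (\cite{Bell81b}), $u$ is the Bergman projection of $J\cdot(G\circ F)$. In view of \eqref{dist}, $|(u,g)|\leq C'\|\delta^{M_{1}+1}g\|$. By \eqref{slope}, $\|\delta^{M_{1}+1}Z\|\lesssim r[Z]_{r}$ for every $Z$ and $r$. Thus
\[
|(u,g)|\leq C'(1+\|u\|_{*}+A(r_{1}))\;.
\]
Now $(f,b)=(u,g)+\sum_{j}(f,Z_{j})$, and $|(f,Z_{j})|\lesssim A(s_{j})[Z_{j}]_{s_{j}}$ by \eqref{pair}. Let $r_{1}\to0$, so that $A(r_{1})\to0$. Then \eqref{positive} and \eqref{correct} give
\[
\|u\|_{*}^{2}\lesssim\ep_{3}\|u\|_{*}^{2}+C'(1+\|u\|_{*})\;.
\]
For $\ep_{3}$ small, $\|u\|_{*}\leq C'$, as required.
\end{proof}

\section{The mapping off the porous set}\label{off}

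From now on, $\Omega$ satisfies \eqref{porous} and \eqref{exact}. The latter implies that $R$ is Lipschitz. We extend functions on $b\Omega$ by composing with $\pi$. The first lemma is a scale invariant form of the division theorem in \cite{BellCatlin82, DF82}.

\begin{lemma}\label{division}
Let $R:b\Omega\to[0,1]$ be any Lipschitz function. Suppose that $|\nabla^{j}(JF^{\beta})|\leq C_{j,\beta}R^{-j-n}$ on $\{\delta\leq cR\}$ for all $j$ and $\beta$. Then, after $c$ is decreased,
\begin{equation}\label{conormal}
|\nabla^{j}F|\leq C_{j,\ep}R^{-j-\ep}\quad\text{on }\{\delta\leq cR\}\;,\qquad j\geq1,\ \ep>0\;.
\end{equation}
\end{lemma}
\begin{proof}
We first note that
\begin{equation}\label{Jlower}
\sup_{B(z,\delta(z)/2)}|J|\gtrsim\delta(z)^{C}\;.
\end{equation}
Indeed, each coordinate of a point of $F^{-1}(w)$ is a root of a monic polynomial whose coefficients are bounded holomorphic functions of $w$. By Cauchy's estimates, \eqref{dist}, and the H\"older continuity of roots, a segment of length $\delta(z)^{C}$ from $F(z)$ lifts to a path from $z$ in $B(z,\delta(z)/2)$. The image of this ball therefore contains a ball of radius $\delta(z)^{C}$, and \eqref{Jlower} follows by comparing volumes.

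It suffices to prove $|\nabla^{j}F|\leq C_{j,\ep}R^{-j}\delta^{-\ep}$, since integrating this estimate for $j+1$ along normals gives \eqref{conormal}. Suppose it fails for a component $f$ of $F$ along a sequence $z_{l}$. Write $\delta_{l}$ and $R_{l}$ for the values at $z_{l}$. Cauchy's estimates force $\delta_{l}\to0$ and $\delta_{l}/R_{l}\lesssim\delta_{l}^{\ep/j}$.

Fix a free ultrafilter. On the ring of sequences $c_{l}\in\C$ bounded by a power of $1/\delta_{l}$, put $|(c_{l})|=\lim|c_{l}|^{1/\log(1/\delta_{l})}$. The quotient by the sequences of absolute value zero is a non--archimedean valued field. Let $\mathbb{K}$ be its completion. Let $\mathbb{T}\subset\mathbb{K}[[x_{1},\dots,x_{n}]]$ be the Tate algebra of series whose coefficients tend to zero. It is factorial, and the maximum of the absolute values of the coefficients is a multiplicative norm on it (\cite{BGR84}, sections 5.1.2 and 5.2.6).

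Expand $f$ and $Jf^{i}$, evaluated at $z_{l}+R_{l}\delta_{l}^{\ep/2j}x$, in powers of $x$. This defines formal series $\hat f$ and $\hat J\hat f^{i}$ over $\mathbb{K}$. By hypothesis, the coefficients of $\hat J\hat f^{i}$ of degree $d$ have absolute value at most $e^{n-d\ep/2j}$. So all $\hat J\hat f^{i}$ belong to $\mathbb{T}$ and have norm at most $e^{n}$. Moreover $\hat J\neq0$. Otherwise Taylor's formula, whose remainder of order $d$ on $B(z_{l},\delta_{l}/2)$ is $O((\delta_{l}/R_{l})^{d}R_{l}^{-n})$, would contradict \eqref{Jlower}. Now $\hat J^{i-1}$ divides $(\hat J\hat f)^{i}$ in $\mathbb{T}$ for every $i$, so $\hat f\in\mathbb{T}$ by unique factorization. By multiplicativity, $\hat f$ has norm at most one. But by the choice of $z_{l}$, some coefficient of $\hat f$ of degree $j$ has absolute value at least $e^{\ep/2}$. This is a contradiction.
\end{proof}

\begin{proposition}\label{offZ}
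$F$ satisfies \eqref{conormal}. In particular, it is smooth up to the boundary where $R>0$.
\end{proposition}
\begin{proof}
Given $M$, let $k>M$ and $\ep$ be as in Proposition \ref{weighted} with $\gamma=0$. Take $\psi$ and $\lambda$ from \eqref{exact} with a parameter much smaller than $(\ep/M)^{2}$, and put
\[
\phi=M\log\max(e^{\psi}R/\delta,K)\;,\qquad h=h^{0}+H_{\lambda}\;.
\]
Where $e^{\psi}R>K\delta$, we have $d\phi+M\omega=M(\alpha+d\log R+d\psi)$, and $\pi_{*}v=v+O(\delta|v|_{h})$. There the last term of \eqref{exact} is $O(|v|_{h}^{2}/K)$. So \eqref{hyp} holds on a thin collar when $K$ is large.

For $u=JF^{\beta}$, Proposition \ref{weighted} and the mean value inequality give $|\nabla^{k}u|\leq CR^{-M}\delta^{M-k-n}$ on $\{\delta\leq cR\}$. Take $M=j+n+1$ and integrate along normals from $\delta=cR$, where $|\nabla^{i}u|\leq C_{i}R^{-i-n}$. This gives the hypothesis of Lemma \ref{division}.
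\end{proof}

Where $R>0$, let $\mu$ be the inner normal derivative of $\delta'\circ F$ on $b\Omega$. The next lemma contains a scale invariant Hopf lemma and compares the two D'Angelo forms.

\begin{lemma}\label{hopf}
Let $\ep>0$, $p\in b\Omega$, and $0<y\leq R(p)$, with $y$ sufficiently small. Put $r=y^{1+\ep}$. Then $r\mu(p)\approx\delta'(F(S_{r}p))$, and for $v$ tangent to $b\Omega$ at $p$,
\begin{equation}\label{compare}
|(d\log\mu+F^{*}\alpha'-\alpha)(v)|^{2}\lesssim\frac{\Le(v)}{r}+\frac{|v_{N}|^{2}}{r^{2}}\;.
\end{equation}
The constants depend on $\ep$, but not on $p$ or $y$.
\end{lemma}
\begin{proof}
Consider $G(\zeta)=\delta'(F(p+r\zeta\nu(p)))$ on the part of $\{|\zeta|<2\}$ where it is defined. As $y\to0$, this set converges smoothly to the right half disc. By \eqref{conormal}, $r|\nabla F|\to0$ there, so \eqref{levi} on $\Omega'$ gives $\Delta G\leq o(1)(|\nabla G|+G)$. Also $G(1)\gtrsim r^{1/\eta}$. By the Taylor argument, $G$ differs in $C^{2}$ by $o(G(1))$ from a polynomial of bounded degree.

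Along any sequence with $y\to0$, a subsequence of $G/\|G\|_{C^{2}}$ therefore converges in $C^{2}$ to a nonzero polynomial. The limit is nonnegative and superharmonic on the half disc, and vanishes on the diameter. It is thus positive at $1$ and, by the Hopf lemma, has positive normal derivative at $0$. Consequently
\[
\|G\|_{C^{2}}\approx G(1)\approx r\mu(p)\;.
\]
In particular $|T\mu|\lesssim\mu/r$, which gives \eqref{compare} for $v=T$. Write $F_{*}T=\mu T'+Y$, with $Y$ complex tangential. The bound on $\Delta G(0)$ and \eqref{levi} give $\Le'(Y)\lesssim\mu/r$.

On the boundary, $F^{*}\theta'=\mu\theta$. Take the exterior derivative and evaluate it on $T$ and a complex tangential $v$. The result is
\[
\mu\alpha'(F_{*}v)+d\theta'(Y,F_{*}v)=\mu\alpha(v)-d\mu(v)\;.
\]
Since $|d\theta'(Y,F_{*}v)|^{2}\lesssim\Le'(Y)\Le'(F_{*}v)$ and $\Le'(F_{*}v)=\mu\Le(v)$, \eqref{compare} follows.
\end{proof}

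\section{Proof of Theorem \ref{main}}\label{proof}

Write $\omega'=d\delta'/\delta'+\alpha'$. We first show that $F^{*}\omega'$ is small along long paths on which $\omega$ is small, even if they lie over the porous set.

\begin{lemma}\label{path}
There is a constant $C_{2}$ such that for every small $a>0$ there is an admissible $h$ on some collar with the following property. If a piecewise smooth path $z$ in the collar starts at a point where $\delta=e^{-L}$, and
\[
\int|\dot z|_{h}\leq\frac{L}{2}\;,\qquad\int|\omega(\dot z)|\leq\frac{aL}{8}\;,
\]
then $|\int_{z}F^{*}\omega'|\leq C_{2}aL$.
\end{lemma}
\begin{proof}
Take $\psi$ and $\lambda$ from \eqref{exact} with $\ep\ll a^{2}$, and let $h=h^{0}+H_{\lambda}+h^{a}$. The collar will be thin in terms of $a$, so $L$ is large. We write $\delta=\delta(z)$ along the path; then $e^{-3L/2}\leq\delta\leq e^{-L/2}$. The idea is to shift the path in the direction of $T$ to a boundary path along which Lemma \ref{hopf} applies.

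Define $y$ along the path by $\dot y=-\alpha(\dot z)y$, with initial value $e^{-L+aL/4}$. The logarithmic derivative of $y/\delta$ is $-\omega(\dot z)$, so
\[
e^{aL/8}\leq y/\delta\leq e^{3aL/8}\leq\delta^{-3a/4}\;.
\]
By \eqref{porous}, there is $\vartheta\in[-1,1]$ such that the path $q=\pi(\pi(z)+it\nu(z))$, where $t=\vartheta y$, satisfies $R(q)\geq cy$ initially. We have $\dot q=\dot z+O(y|\dot z|_{h})$ and $\nu(q)=\nu(z)+t\,d\nu(T)+O(y^{2})$. By \eqref{alpha},
\[
\theta(\dot q)=\dot t+t\alpha(\dot z)+O\big((\delta+y^{2})|\dot z|_{h}\big)\;.
\]
The first two terms cancel, and $y^{2}\leq\delta$. Together with \eqref{levi}, this gives
\begin{equation}\label{flat}
|\dot q_{N}|\lesssim\delta|\dot z|_{h}\;,\qquad\Le(\dot q)\lesssim\delta|\dot z|_{h}^{2}\;,\qquad\alpha(\dot q)=-\dot y/y+O(y|\dot z|_{h})\;.
\end{equation}

Put $y_{0}=ye^{-aL/32}$. As long as $R(q)\geq y_{0}$, we have $\delta/R(q)\leq e^{-aL/16}$. Then \eqref{exact} and \eqref{flat} show that $\log(R(q)/y)$ has changed by at most $C\ep^{1/2}L+O(1)$, which is less than $aL/64$. By continuity, $R(q)\geq y_{0}$ on the whole path.

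Apply Lemma \ref{hopf} with $r=y_{0}^{1+a/64}$. Note that $r\geq ye^{-aL/16}\geq\delta^{1-a/24}$. Integrating \eqref{compare} and using \eqref{flat}, we find
\begin{equation}\label{alongq}
\int_{q}\big(d\log(\mu y)+F^{*}\alpha'\big)=o(1)\qquad(L\to\infty)\;.
\end{equation}
At both endpoints, Lemmas \ref{hopf} and \ref{harnack} give
\begin{equation}\label{ends}
\log(\mu y)=\log\delta'(F(S_{r}q))+O(aL)=\log\delta'(F(z))+O(aL)\;.
\end{equation}
Here and below, the constant in $O(aL)$ is independent of $a$ once $L$ is large.

It remains to compare the integrals of $F^{*}\alpha'$ over $z$ and $q$. Join each point $z$ to the corresponding point $q$ by the polygon with vertices $z$, $S_{y}z$, $S_{y}q$, $q$. We have $|\nabla F(x)|\lesssim1/\delta(x)$ everywhere, and $|\nabla F|\lesssim1/r$ within distance $r$ of $q$. So the integral of $F^{*}\alpha'$ over a polygon is $O(aL)$.

To estimate the integral of $F^{*}d\alpha'$ over the surface swept out by the polygons, fix $z$ and put
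\[
G_{x}(v)=|F_{*}v|^{2}+\delta(z)^{-\eta/4}Q'(F_{*}v)\;,\qquad|x-z|\lesssim y\;,
\]
with $F_{*}$ taken at $x$. By \eqref{dist}, $\delta'(F(x))\lesssim\delta^{\eta/2}$. So \eqref{Psi} and Lemma \ref{closed} on $\Omega'$ give
\[
G_{x}\lesssim H_{\Psi}(x)\;,\qquad|F^{*}d\alpha'(v,w)|\lesssim\delta^{\eta/8}G_{x}(v)^{1/2}G_{x}(w)^{1/2}\;.
\]
We claim that $G_{x}\leq C_{a}\delta^{-Ca}h_{z}$ for $x$ on the polygon. If $\delta(x)\geq\delta$, apply the Taylor argument to $G(v)$ on $B(x,\delta^{1+a/2})$, using Cauchy's estimates for $F$. Otherwise $|x-q|<\delta$, and we apply it on $\Omega\cap B(q,5\delta)$, using \eqref{conormal}. In either case the set contains a ball of comparable radius inside $\Gamma(z)$, and the claim follows from the definition of $h^{a}$.

The tangent vectors to the surface are $\dot z+O(y|\dot z|_{h})$ along the path and $O(y)$ across it. The surface integral is thus at most $C_{a}L\sup\delta^{\eta/8-Ca}$, which is $o(1)$ for small $a$. By Stokes' theorem, $\int_{z}F^{*}\alpha'=\int_{q}F^{*}\alpha'+O(aL)$. Combining this with \eqref{alongq} and \eqref{ends} proves the lemma.
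\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M\geq1$. Take $k>M$ and $\ep$ from Proposition \ref{weighted} for the constant $8C_{2}M$ and the form $\gamma=M\alpha'$. Choose $a$ so small that $2C_{2}a\leq\min(\ep/M,\eta/2)$. Let $h$ and the collar $\{0<\delta\leq\delta_{1}\}$ be given by Lemma \ref{path}. For $x$ in the collar, define
\[
\phi(x)=\inf\int\Big(F^{*}\alpha'(\dot z)+8C_{2}|\omega(\dot z)|+2C_{2}a|\dot z|_{h}\Big)\;,
\]
where the infimum is over paths in the collar from $\{\delta=\delta_{1}\}$ to $x$.

Cut such a path into consecutive maximal pieces satisfying the hypotheses of Lemma \ref{path}, each with its own $L$. On every piece but the last, one of the two hypotheses holds with equality. The last two terms of the integrand then contribute at least $C_{2}aL$. By the lemma, the integral over the piece is therefore at least the decrease of $\log\delta'\circ F$ along it. On the last piece the same holds up to an error $C_{2}aL\leq2C_{2}a\log(1/\delta(x))$. Summing and using \eqref{dist}, we get
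\[
\phi\geq\frac{\eta}{2}\log\frac{1}{\delta}-C\;.
\]
In particular, $\phi$ is finite. Extending paths by short segments shows that $\phi$ is locally Lipschitz and that $|d\phi(v)-\alpha'(F_{*}v)|\leq8C_{2}|\omega(v)|+2C_{2}a|v|_{h}$ almost everywhere.

Proposition \ref{weighted} thus applies to $M\phi$, and gives $\delta^{k-M\eta/2}\nabla^{k}(JF^{\beta})\in L^{2}(\Omega)$. Hence all derivatives of $JF^{\beta}$ of order less than $M\eta/2-n$ are bounded. Since $M$ is arbitrary, Lemma \ref{division} applies with $R\equiv1$, and all derivatives of $F$ are bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wind}]
Locally in $V$, put $U=\tau e^{-i(u+i\tilde u)}$. Then $\rho=s-2\re U$ is a plurisubharmonic local defining function. The function $R=|U|/|\partial\rho|$ on $b\Omega\cap V$ does not depend on the choice of $\tilde u$. We shrink $V$ slightly so that all estimates are uniform.

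Let $v$ be complex tangential. Inserting $\nu=-\nabla\rho/|\nabla\rho|$ into \eqref{alpha} shows that $\alpha(v)-d\log|\partial\rho|(v)$ is dominated by the mixed complex Hessian of $\rho$ on $v$ and $\nu$. This is $O(\Le(v)^{1/2})$ because $\rho$ is plurisubharmonic. Also $dU(v)=\partial s(v)$, and $s\leq2|U|$ on $b\Omega$. Therefore
\[
\big|d\log|U|(v)\big|^{2}\leq\frac{CsH_{s}(v)}{|U|^{2}}\lesssim\frac{\Le(v)}{R}\;.
\]
Since $|T\log R|\lesssim1/R$, we obtain \eqref{exact} in $V$ with $\psi_{\ep}=\lambda_{\ep}=0$. At boundary points where $\tau=0$, we have $\sigma=0$, hence $d\sigma=0$, and so $d\tau(\nu)\neq0$. This gives \eqref{porous}. Outside a smaller neighborhood of these points and of the weakly pseudoconvex points, continue $R$ as any positive smooth function. There \eqref{exact} is trivial, because $\Le(v)+|v_{N}|^{2}\gtrsim|v|^{2}$. Finally, multiply $R$ by a constant so that $R\leq1$.
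\end{proof}

\begin{proof}[Proof of Corollary \ref{worms}]
By \cite{BarrettSahutoglu12, CalamaiDallAra24} (and \cite{DF77a} for $n=2$), in suitable coordinates $(z,w)$ these domains have defining functions as in Corollary \ref{wind}, with $\tau=w_{1}$, and they are strictly pseudoconvex where $w\neq0$. The function $\sigma$ is a sum of terms of two kinds. One is $\beta(z)|w|^{2}$, where $\log\beta$ is plurisubharmonic. The others are multiples of $e^{-1/d}$, extended by zero where $d\leq0$, with $d(z)$ strictly plurisubharmonic near $\{d=0\}$.

After multiplication by $e^{\tilde u}$, the first term has a plurisubharmonic logarithm. Each of the others has a plurisubharmonic square root near $\{d\leq0\}$, by \cite{CalamaiDallAra24}, Lemma 3, applied to $\tilde u/2$ and $2d$. So every term satisfies $|\partial s|^{2}\leq2sH_{s}$. By the Cauchy--Schwarz inequality so does their sum, and Corollary \ref{wind} applies.
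\end{proof}

\begin{thebibliography}{99}

\bibitem{Barrett92} D.~E. Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem{BarrettSahutoglu12} D.~E. Barrett and S.~\c{S}ahuto\u{g}lu, \emph{Irregularity of the Bergman projection on worm domains in $\C^{n}$}, Michigan Math. J. \textbf{61} (2012), 187--198.

\bibitem{Bell81} S.~Bell, \emph{Biholomorphic mappings and the $\db$--problem}, Ann. of Math. \textbf{114} (1981), 103--113.

\bibitem{Bell81b} S.~Bell, \emph{Proper holomorphic mappings and the Bergman projection}, Duke Math. J. \textbf{48} (1981), 167--175.

\bibitem{BellCatlin82} S.~Bell and D.~Catlin, \emph{Boundary regularity of proper holomorphic mappings}, Duke Math. J. \textbf{49} (1982), 385--396.

\bibitem{BellLigocka80} S.~Bell and E.~Ligocka, \emph{A simplification and extension of Fefferman's theorem on biholomorphic mappings}, Invent. Math. \textbf{57} (1980), 283--289.

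\bibitem{BernChar00} B.~Berndtsson and Ph.~Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem{BoasStraube93} H.~P. Boas and E.~J. Straube, \emph{De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\db$--Neumann problem}, J. Geom. Anal. \textbf{3} (1993), 225--235.

\bibitem{BGR84} S.~Bosch, U.~G\"untzer, and R.~Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem{CalamaiDallAra24} S.~Calamai and G.~M. Dall'Ara, \emph{Higher dimensional worm domains}, arXiv:2410.08736.

\bibitem{Chen93} S.-C. Chen, \emph{Characterization of automorphisms on the Barrett and the Diederich--Forn\ae ss worm domains}, Trans. Amer. Math. Soc. \textbf{338} (1993), 431--440.

\bibitem{Christ96} M.~Christ, \emph{Global $C^{\infty}$ irregularity of the $\db$--Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

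\bibitem{DF77a} K.~Diederich and J.~E. Forn\ae ss, \emph{Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{DF77b} K.~Diederich and J.~E. Forn\ae ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. \textbf{39} (1977), 129--141.

\bibitem{DF82} K.~Diederich and J.~E. Forn\ae ss, \emph{Boundary regularity of proper holomorphic mappings}, Invent. Math. \textbf{67} (1982), 363--384.

\bibitem{Edigarian26} A.~Edigarian, \emph{On the extension of proper holomorphic mappings between domains with real-analytic boundaries}, arXiv:2612.38749.

\bibitem{Fefferman74} C.~Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974), 1--65.

\bibitem{Kohn73} J.~J. Kohn, \emph{Global regularity for $\db$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

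\bibitem{LiuStraube22} B.~Liu and E.~J. Straube, \emph{Diederich--Forn\ae ss index and global regularity in the $\db$--Neumann problem: domains with comparable Levi eigenvalues}, arXiv:2207.14197.

\bibitem{PSS17} S.~Pinchuk, R.~Shafikov, and A.~Sukhov, \emph{Some aspects of holomorphic mappings: a survey}, Proc. Steklov Inst. Math. \textbf{298} (2017), 212--247.

\bibitem{Range78} R.~M. Range, \emph{The Carath\'eodory metric and holomorphic maps on a class of weakly pseudoconvex domains}, Pacific J. Math. \textbf{78} (1978), 173--189.

\bibitem{Straube10} E.~J. Straube, \emph{Lectures on the $L^{2}$--Sobolev Theory of the $\db$--Neumann Problem}, European Mathematical Society, 2010.

\end{thebibliography}

\end{document}
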